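\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\conv}{conv}

\title{Monotone Cycles and the Positive Bergman Complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A subset of $\R^n$ is monotone for an oriented matroid $M$ of rank $r$ if no difference of two of its points conforms to a signed circuit of $M$. The positive Bergman fan of $M$ is monotone, as are the positive and real tropical linear spaces with underlying oriented matroid $M$. We prove that every monotone polyhedral set of pure dimension $r$ without boundary is carried onto a linear subspace by a PL homeomorphism of $\R^n$. This contains the theorem of Ardila, Klivans and Williams on the positive Bergman complex. We then define the positive Bergman complex of an arbitrary subdivision of $M$ and show that it is a PL ball or sphere. In particular, every triangulation of an oriented matroid is a PL ball or sphere, as Anderson had shown for Euclidean oriented matroids.
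\end{abstract}

\maketitle

\section{Introduction}

In \cite{AKW}, Ardila, Klivans and Williams introduced the \emph{positive Bergman complex} $\B^+(M)$ of an oriented matroid $M$. They identified its fine subdivision with the order complex of the proper part of the Las Vergnas face lattice, in analogy with the unoriented case \cite{AK}. When $M$ is acyclic, it follows that $\B^+(M)$ is a sphere.

Several larger spaces of the same kind have been studied since. Celaya \cite{Celaya} assembled the positive Bergman fans of all reorientations of $M$ into the \emph{real Bergman fan}, which is homeomorphic to Euclidean space; see also \cite{CLY,RRS} for the relation with patchworking. Most recently, Olarte, Rinc\'on and Smith \cite{ORS} allowed arbitrary valuations. They proved that every real tropical linear space is homeomorphic to Euclidean space, and that its closed positive part is homeomorphic to a convex cone.

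An older question asks for the topological type of a \emph{triangulation} of an oriented matroid. These objects were introduced by Billera and Munson \cite{BM}, and they are the local models for MacPherson's combinatorial differential manifolds \cite{MacPherson}. Anderson \cite{Anderson} proved that triangulations of \emph{Euclidean} oriented matroids are PL balls or spheres. Santos \cite{Santos} developed the general theory, and Rambau \cite{Rambau} extended one step of Anderson's proof to all \emph{circuit admissible} triangulations. As far as we know, the topological type of a general triangulation has remained open.

We show that a single property accounts for the topology of all these spaces. A set is \emph{monotone} for $M$ if no difference of two of its points conforms to a signed circuit. Our main result, Theorem~\ref{main}, states that a monotone polyhedral set $L\subseteq\R^n$ of pure dimension $r=\operatorname{rank}M$ without boundary is an unknotted PL copy of $\R^r$, and that no larger set is monotone. We do not assume that $L$ is cut out by tropical equations, or that $M$ is realizable or Euclidean. Both parts of the theorem of \cite{AKW} follow, and the tropical linear spaces of \cite{ORS} turn out to be unknotted.

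Every subdivision of $M$ has a positive Bergman complex of its own, and the complex of \cite{AKW} comes from the trivial subdivision. We prove in Theorem~\ref{subdiv} that this complex is always a PL ball or sphere. This settles the question above: every triangulation of an oriented matroid is a PL ball or sphere, and it is also circuit admissible.

The proof studies the incidences between points of $L$ and half-spaces by means of Quillen's Theorems A and B, which Anderson and Davis \cite{AD} applied earlier to matroid bundles. To pass from homotopy type to PL type we use the Poincar\'e conjecture in dimensions other than four, and a direct argument in dimension four.

We proceed as follows. Section~\ref{sec:cycles} introduces monotone cycles and states the main theorem. Section~\ref{sec:omega} describes a cone $\Omega$ of linear functionals attached to $M$. In Section~\ref{sec:half} we show that the half-spaces which these functionals cut from a monotone cycle are contractible, and in Section~\ref{sec:PL} we complete the proof. Sections~\ref{sec:trop} and~\ref{sec:subdiv} treat tropical linear spaces and subdivisions.

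Our terminology for oriented matroids is that of \cite{RedBook}, and all circuits are signed. Polyhedral complexes are finite, their cells are relatively open, and we identify a complex $P$ with its poset of nonempty cells. A cell is \emph{pointed} if its closure has a vertex. Topological statements about a poset $P$ refer to its order complex $\Delta(P)$, and $\simeq$ denotes homotopy equivalence. Contractible spaces are nonempty.

\section{Monotone Cycles}\label{sec:cycles}

Let $M$ be an oriented matroid of rank $r$ on $E=[n]$. For sign vectors, $X\le Y$ means that $X_e\in\{0,Y_e\}$ for all $e$. For $x\in\R^E$ we write $X\le x$ in place of $X\le\sign(x)$. A vector or sign vector $x$ is \emph{acyclic} if no circuit $C$ satisfies $C\le x$. By the Farkas lemma \cite[Section 3.4]{RedBook}, this holds if and only if $\sign(x)\le X$ for some covector $X$. A set $L\subseteq\R^E$ is \emph{monotone} for $M$ if
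\[
x-y \text{ is acyclic for all } x,y\in L.
\]

A \emph{cycle} is the support $L\subseteq \R^E$ of a nonempty polyhedral complex of pure dimension $r$ in which every $(r-1)$-cell is a face of at least two $r$-cells. This condition does not depend on the choice of complex. The closed $r$-cells are the \emph{facets}. We call $L$ a \emph{fan} if it is invariant under positive scaling.

\begin{example}
If $n=2$ and the circuits are $\pm 1\bar2$, then the monotone cycles are the nondecreasing polygonal curves that are unbounded in both directions. These are maximal monotone relations in the sense of Minty \cite{Minty}, from whom we borrow the name. If the circuits are $\pm12$, we get the nonincreasing curves. One of them is the line $x_1+x_2=0$, the real Bergman fan of $M$. Another is the boundary of the positive quadrant, which comes from the unique triangulation of $M$.
\end{example}

\begin{theorem}\label{main}
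Let $M$ be an oriented matroid of rank $r$ on $[n]$, and let $L$ be a monotone cycle for $M$.
\begin{enumerate}
\item[1.] Some PL homeomorphism of $\R^n$ carries $L$ onto a linear subspace of dimension $r$. In particular, if $L$ is a fan, then its link at the origin is an unknotted PL $(r-1)$-sphere in $S^{n-1}$.
\item[2.] $L$ is maximal: no monotone set contains it properly.
\end{enumerate}
\end{theorem}

We begin with the two operations on which our inductions rest. The \emph{tangent cone} of $L$ at $x\in L$ is
\[
L_x=\{v : x+\eps v\in L \text{ for all small } \eps>0\}.
\]
It is a cycle if $L$ is a cycle, and it is monotone if $L$ is monotone.

\begin{lemma}\label{slice}
Let $L$ be a monotone cycle with $L+\R w=L$, where $w_f\ne0$. Then $L=\R w\oplus L'$, where $L'=L\cap\{x_f=0\}\subseteq\R^{E\setminus f}$ is a monotone cycle for $M/f$.
\end{lemma}

\begin{proof}
Since $w$ is acyclic, $f$ is not a loop. So $M/f$ has rank $r-1$, and $L'$ is a cycle of that dimension. Suppose that $C'\le x-y$ for some $x,y\in L'$ and some circuit $C'$ of $M/f$. Choose a circuit $C$ of $M$ with $C\setminus f=C'$. Then $C\le (x+\eps w)-y$ for a small $\eps$ of suitable sign, which is a contradiction.
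\end{proof}

Oriented matroids of rank or corank at most two are realizable \cite[Section 8.2]{RedBook}, so the next lemma applies to them.

\begin{lemma}\label{real}
If $M$ is realized by the columns of an $r\times n$ matrix $A$, then $A$ maps every monotone cycle $L$ homeomorphically onto $\R^r$, and Theorem~\ref{main} holds for $L$.
\end{lemma}

\begin{proof}
No nonzero vector of $\ker A$ is acyclic, so $A$ is injective on every monotone set. Hence two facets of $L$ that share an $(r-1)$-cell are mapped to opposite sides of the image of that cell. The polyhedral set $A(L)$ therefore has no boundary, and it equals $\R^r$. It follows that $L$ is maximal. It also follows that $L$ is the graph of a PL map $(\ker A)^\perp\to\ker A$, and subtracting this map straightens $L$.
\end{proof}

\section{The Cone $\Omega$ of an Oriented Matroid}\label{sec:omega}

We first record the tools from poset topology that we need. Our spaces have the homotopy type of CW complexes, so we do not distinguish weak equivalences from homotopy equivalences.

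\begin{lemma}\cite{McCord}\label{mccord}
Let $f:Y\to P$ be a map from a space to a finite poset. If $f^{-1}(P_{\ge p})$ is open and contractible for every $p\in P$, then $Y\simeq P$. These equivalences are compatible with inclusions.
\end{lemma}

The open star of a cell in a polyhedral complex is star-shaped about each point of that cell. So an open union of cells is equivalent to the poset of those cells. Likewise, the intersection of a complex with an open convex set is equivalent to the poset of cells meeting that set. We use these two facts without comment.

For an upper set $I$ in a product $P\times Q$ of finite posets, let $I_p=\{q:(p,q)\in I\}$ and $I^q=\{p:(p,q)\in I\}$. The preimage of $P_{\le p}$ in $I$ retracts to $I_p$ by $(p',q)\mapsto(p,q)$. Quillen's Theorems A and B therefore take the following form.

\begin{lemma}\cite{Quillen}\label{quillen}
Let $I\subseteq P\times Q$ be an upper set.
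\begin{enumerate}
\item[(a)] If every $I_p$ is contractible, then $I\to P$ is a homotopy equivalence.
\item[(b)] If $I_p\subseteq I_{p'}$ is a homotopy equivalence whenever $p\le p'$, then $I_p$ is the homotopy fiber of $I\to P$ over $p$.
\item[(c)] If every inclusion $I_p\subseteq Q$ is a homotopy equivalence, then so is $I\subseteq P\times Q$.
\end{enumerate}
\end{lemma}

Part (c) follows from (b) by comparing long exact sequences.

Let $\cL$ be the poset of nonzero covectors of $M$. By the topological representation theorem \cite[Sections 5.1, 5.2]{RedBook}, $\cL$ is the face poset of a regular cell decomposition of $S^{r-1}$ by pseudospheres, and every intersection of closed sides of these pseudospheres is a ball or a sphere. For a nonzero acyclic sign vector $Z$, the intersection
\[
\cL[Z]=\{X\in\cL: X_eZ_e\ge0 \text{ for all } e\}
\]
contains a tope and is not all of $\cL$. Hence \emph{$\cL[Z]$ is an $(r-1)$-ball}.

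For $X\in\cL$ let $O_X=\{a\in\R^E: X\le a\}$, which is an open convex cone. We define
\[
\Omega=\bigcup_{X\in\cL}O_X ,
\]
and we regard $a\in\Omega$ as the functional $\ip a{\cdot}$. Note that $\Omega$ is open and $-\Omega=\Omega$. For $G\subseteq\R^E$ put
\[
\Omega_G=\{a\in\Omega:\ip ag>0\text{ for some }g\in G\}.
\]

\begin{proposition}\label{omega}
We have $\Omega\simeq S^{r-1}$. Let $G$ be a nonempty set of vectors which all have the same sign vector $Z\ne0$. If $Z$ is acyclic, then $\Omega_G$ is contractible. Otherwise the inclusion $\Omega_G\subseteq\Omega$ is a homotopy equivalence.
\end{proposition}

\begin{proof}
For $a\in\Omega$, let $X(a)\in\cL$ be the composition of all covectors $X\le a$. The preimage of $\cL_{\ge X}$ under this map is $O_X$, so Lemma~\ref{mccord} gives $\Omega\simeq\cL\simeq S^{r-1}$.

If $X\ge -Z$, then $O_X\cap\Omega_G$ is empty. Otherwise there is an $e$ with $Z_e\ne0$ and $X_e\in\{0,Z_e\}$. Fix $g\in G$. Increasing $Z_ea_e$ preserves $O_X\cap\Omega_G$, and it eventually moves any compact subset into the nonempty convex set $O_X\cap\{\ip ag>0\}$. Thus $O_X\cap\Omega_G$ is contractible, and Lemma~\ref{mccord} gives
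\[
\Omega_G\simeq\cL':=\{X\in\cL: X\not\ge -Z\}.
\]
If $Z$ is not acyclic, then $\cL'=\cL$. If $Z$ is acyclic, then $\cL'$ is the union of the closed sides $\{X: X_eZ_e\ge0\}$ with $Z_e\neq0$. Every intersection of some of these sides is a ball $\cL[Z']$ with $0\ne Z'\le Z$. So $\cL'$ is contractible by the nerve theorem.
\end{proof}

\section{Half-spaces of a Monotone Cycle}\label{sec:half}

For a fan $L$ and a vector $a$, write $L(a)=\{x\in L:\ip ax>0\}$. We say that a cycle $L$ is \emph{regular at $x$} if $L_x(a)$ is contractible for every $a\in\Omega$. The aim of this section is to prove that monotone cycles are regular at every point. The first two lemmas are standard arguments from PL Morse theory; compare \cite{BB}.

\begin{lemma}\label{morse}
Let $L$ be a cycle which is regular at every point. Then the inclusion $\{x\in L:\ip ax>t\}\subseteq L$ is a homotopy equivalence for all $a\in\Omega$ and $t\in\R$.
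\end{lemma}

\begin{proof}
Put $h=\ip a\cdot$. Choose a complex $P$ on $L$ with pointed cells, and let $P(t)$ be the poset of cells meeting $\{h>t\}$. This poset equals $P$ for $t\ll0$, and it changes only when $t$ reaches the value $c$ of $h$ at a vertex. So it suffices to compare $\{h>c\}$ with $\{h>c-\eps\}$ for small $\eps>0$.

Cut $P$ along $\{h=c\}$, and let $P'$ be the subcomplex where $h\ge c$. Sending a cell to its largest face in $P'$ is a deformation retraction of $P(c-\eps)$ onto $P'$. A cell $\sigma\in P'\setminus P(c)$ lies in $\{h=c\}$, and the cells of $P(c)$ above it form a poset equivalent to $L_x(a)$, where $x\in\sigma$. This is contractible, so $P(c)\subseteq P'$ is an equivalence by Quillen's Theorem A.
\end{proof}

Suppose that the cycle $L$ is a fan and that $W$ is a linear subspace with $L+W=L$. Triangulate $L/W$ as the cone over a simplicial complex $T$. For $a\in W^\perp$, let $T_a$ be the subcomplex induced on the vertices where $a$ is positive. Then $T_a\simeq L(a)$.

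\begin{lemma}\label{constant}
Assume that $L$ is regular at every point outside $W$. Let $a\in\Omega\cap W^\perp$, and let $a'\in W^\perp$ have the same sign as $a$ at each vertex of $T$ where $a$ is nonzero. Then $T_a\subseteq T_{a'}$ is a homotopy equivalence. In particular, the homotopy type of $L(a)$ is locally constant on $\Omega\cap W^\perp$.
\end{lemma}

\begin{proof}
Let $\tau$ be a nonempty simplex of $T_{a'}$ with no vertex in $T_a$, and let $K_\tau$ be the intersection of its link with $T_a$. The functional $a$ vanishes on $\tau$. Hence $K_\tau\simeq L_x(a)$ for $x$ in the open cone of $\tau$, and $K_\tau$ is contractible. We obtain $T_{a'}$ from $T_a$ by attaching the joins $\tau*K_\tau$ along $\partial\tau*K_\tau$, in order of increasing $\dim\tau$. Both joins are contractible.
\end{proof}

We now come to the central construction. Fix a cycle $L$ and a point $z\in\R^E$. Choose a complex $P$ on $L$ such that $\sign(x-z)$ is constant on each cell. Its cells are pointed, and $z$ is a vertex if $z\in L$. Let $P^\circ\simeq L\setminus\{z\}$ be the poset of cells other than $z$.

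Consider the central arrangement whose normal vectors are the coordinate vectors, the vectors $v-z$ for the vertices $v\ne z$ of $P$, and the directions of the edges of $P$. Let $\cA\simeq\Omega$ be the poset of its faces that lie in $\Omega$. The \emph{incidence poset} is
\[
I=\{(\alpha,\sigma)\in\cA\times P:\ \ip a{x-z}>0\text{ for some }x\in\sigma\},
\]
where $a$ is any point of $\alpha$. It is an upper set in $\cA\times P$, it lies in $\cA\times P^\circ$, and its fibers are
\[
I_\alpha\simeq\{x\in L:\ip a{x-z}>0\},\qquad I^\sigma\simeq\Omega_{\sigma-z}.
\]
From Proposition~\ref{omega} and Lemma~\ref{quillen}(a) we obtain:
\begin{equation}\label{proj}
\text{if $x-z$ is acyclic for all $x\in L$, then $I\to P^\circ$ is an equivalence.}
\end{equation}

\begin{proposition}\label{apex}
Let $r\ge3$, and let $L$ be a cycle with monotone facets. Suppose that $L$ is a fan, that $L\setminus\{0\}$ is connected, and that $L$ is regular at every nonzero point. Then $L$ is regular at $0$.
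\end{proposition}

\begin{proof}
Take $z=0$, and choose $P$ to be the cone over a simplicial complex $T$. Every point of $L$ lies in a facet together with $0$, so \eqref{proj} gives $I\simeq T$. The fiber $I_\alpha$ retracts onto $T_a$. By Lemmas~\ref{constant} and~\ref{quillen}(b), there is a homotopy fibration
\[
F\longrightarrow T\longrightarrow S^m,\qquad m=r-1\ge2,
\]
where $F$ is a finite complex with $F\simeq L(a)$ for all $a\in\Omega$.

Let $\pi=\pi_1(T)$. Let $\widetilde T$ be the universal cover of $T$, and let $\widetilde F$ be the induced cover of $F$. Then $\widetilde F$ is the homotopy fiber of $\widetilde T\to S^m$, and it is connected and finite-dimensional. Let $j$ be maximal with $H_j(\widetilde F)\ne0$. The Wang sequence
\[
H_{j+m}(\widetilde F)\to H_{j+m}(\widetilde T)\to H_j(\widetilde F)\to H_{j+m-1}(\widetilde F)
\]
has zero at both ends. Since $\dim\widetilde T=m$, we conclude that $j=0$ and $H_m(\widetilde T)\cong\Z$.

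A generator of $H_m(\widetilde T)$ is a finite chain of top dimension, and $\pi$ preserves it up to sign. As $\pi$ acts freely on simplices, $\pi$ is finite. Now $1=\chi(\widetilde F)=|\pi|\,\chi(F)$, so $\pi$ is trivial and $F$ has the homology of a point. Thus $T\to S^m$ is a homology equivalence of simply connected spaces. It is therefore a homotopy equivalence, and $F$ is contractible.
\end{proof}

\begin{proposition}\label{global}
Let $r\ge3$, and let $L$ be a connected cycle which has monotone facets and is regular at every point. Then $L$ is monotone, maximal and contractible.
\end{proposition}

\begin{proof}
By Lemmas~\ref{morse} and~\ref{quillen}(c), for every choice of $z$,
\begin{equation}\label{product}
\text{the inclusion $I\subseteq\cA\times P$ is a homotopy equivalence.}
\end{equation}

First we show that $L$ is monotone, using homology modulo $2$. Suppose that $x_0-z$ is not acyclic for some $x_0,z\in L$. This is an open condition, so we may assume that $z$ is interior to a facet. Let $\sigma_0\in P$ contain $x_0$, and let $R=P_{>z}$, which is an $(r-1)$-sphere. Consider the subposets
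\[
J=I\cap(\cA\times R),\qquad J'=I^{\sigma_0}\times\{\sigma_0\}.
\]
The projection $J\to R$ is an equivalence by Proposition~\ref{omega}, because the facet containing $z$ is monotone. The projection $J\to\cA$ is an equivalence because $L$ is regular at $z$. The projection $J'\to\cA$ is an equivalence by Proposition~\ref{omega}. Both $J$ and $J'$ project into contractible subposets of $P$, namely $P_{\ge z}$ and $\{\sigma_0\}$. Since $P$ is connected, their fundamental classes agree in $H_{r-1}(\cA\times P)$. By \eqref{product} they agree in $H_{r-1}(I)$.

Projecting to $P^\circ$, we find that the class of $R$ vanishes in $H_{r-1}(L\setminus\{z\})$. This class is the boundary of the generator of $H_r(L,L\setminus\{z\})$, so $H_r(L)\ne0$. On the other hand, Lemma~\ref{morse} with $t\gg0$ shows that $L$ is equivalent to a poset of cells containing no vertex. Such a poset has dimension less than $r$, and we have a contradiction.

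Now let $z$ be any point for which $L\cup\{z\}$ is monotone. By \eqref{proj} and \eqref{product}, the inclusion $L\setminus\{z\}\subseteq L$ is equivalent to the projection $S^{r-1}\times L\to L$. This projection is not a homotopy equivalence, so $z\in L$. Hence $L$ is maximal.

Finally, take $z$ interior to a facet, and let $p:\widetilde L\to L$ be the universal cover. Pulling back along $p$ gives, with integer coefficients,
\[
H_{j+r}\bigl(\widetilde L,\widetilde L\setminus p^{-1}(z)\bigr)\cong H_{j+r}\bigl((D^r,S^{r-1})\times\widetilde L\bigr)\cong H_j(\widetilde L).
\]
By excision, the left side is free of rank $|\pi_1(L)|$ for $j=0$, and it vanishes for $j>0$. So $L$ is simply connected and has the homology of a point.
\end{proof}

\begin{theorem}\label{regular}
A monotone cycle is regular at every point.
\end{theorem}

\begin{proof}
Passing to tangent cones, we must show that $L(a)$ is contractible whenever the monotone cycle $L$ is a fan and $a\in\Omega$. We use induction on $r$.

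If $r=0$, then $\Omega$ is empty. If $r=1$, then $M$ is realized by a row vector $A$, and the nonzero covectors are $\pm D$ with $D=\sign(A)$. By Lemma~\ref{real}, $L$ consists of two rays, and $A$ has opposite signs on them. Each nonzero $x\in L$ satisfies $\sign(x)\le D$ or $\sign(x)\le -D$. So every $a\in O_D$ has the same sign as $A$ on each ray, and $L(\pm a)$ is an open ray.

Let $r\ge2$, and let $W$ be the largest linear subspace with $L+W=L$. We use a second, downward induction on $\dim W$. For $x\in L\setminus W$ the cone $L_x$ is invariant under $W+\R x$. So $L$ is regular outside $W$, and Lemma~\ref{constant} applies.

\smallskip
\emph{Case 1: $W\ne0$.} If $a\notin W^\perp$, then $L(a)$ is the product of the cone $L\cap a^\perp$ with an open ray. So let $a\in\Omega\cap W^\perp$, and let $S\ne\emptyset$ be the union of the supports of the vectors in $W$. Choose $X\in\cL$ with $X\le a$.

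Suppose first that $X_f=0$ for some $f\in S$. Take $w\in W$ with $w_f\ne0$, and write $L=\R w\oplus L'$ as in Lemma~\ref{slice}. Then $X\setminus f$ is a nonzero covector of $M/f$, and $L(a)=\R w\oplus L'(a|_{E\setminus f})$ is contractible by induction on $r$.

Suppose instead that $X$ has no zero on $S$. Let $Z$ agree with $X$ on $S$ and vanish elsewhere. For $Y\in\cL[Z]$, the set
\[
U_Y=\{a'\in O_Y: a'|_S=a|_S\}\subseteq\Omega\cap W^\perp
\]
is nonempty and convex, and $U_{Y'}\subseteq U_Y$ when $Y\le Y'$. Since $\cL[Z]$ is a ball, the union of these sets is connected, and it contains $a$. Since $r\ge2$, the ball has a covector $Y$ on its boundary, and this $Y$ vanishes somewhere on $S$. For $a'\in U_Y$, the previous paragraph shows that $L(a')$ is contractible. By Lemma~\ref{constant}, so is $L(a)$.

\smallskip
\emph{Case 2: $W=0$ and $r=2$.} Let $A$ realize $M$. A nonzero vector $a$ in the row space of $A$ lies in $\Omega$, and $L(a)$ is homeomorphic to an open half-plane by Lemma~\ref{real}. Since $\Omega$ is connected, Lemma~\ref{constant} gives the claim for all $a\in\Omega$.

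\smallskip
\emph{Case 3: $W=0$ and $r\ge3$.} Let $L'$ be the closure of a component of $L\setminus\{0\}$. It is a cycle, and it is regular at every point by Proposition~\ref{apex}. It is maximal by Proposition~\ref{global}, so $L=L'$.
\end{proof}

\begin{corollary}\label{contractible}
A monotone cycle $L$ is maximal and contractible. The set $\{x\in L:\ip ax>t\}$ is contractible for all $a\in\Omega$ and $t\in\R$.
\end{corollary}

\begin{proof}
For $r\le2$, the first sentence follows from Lemma~\ref{real}. For $r\ge3$, apply Proposition~\ref{global} to a connected component of $L$. That component is maximal, so it equals $L$. The second sentence then follows from Lemma~\ref{morse}.
\end{proof}

This proves part 2 of Theorem~\ref{main}. Theorem~\ref{regular} and Propositions~\ref{apex} and~\ref{global} also give a local criterion, which we will use for subdivisions.

\begin{corollary}\label{local}
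Let $r\ge3$, and let the cycle $L$ be a fan such that $L\setminus\{0\}$ is connected. If $L_x$ is monotone for every nonzero $x\in L$, then $L$ is monotone.
\end{corollary}

\section{Topology of a Monotone Cycle}\label{sec:PL}

We now determine the PL type of a monotone cycle. We rely on two classical theorems.

\begin{theorem}\cite{Smale,KM,MT}\label{poincare}
If $d\ne4$, then a closed PL $d$-manifold homotopy equivalent to $S^d$ is a PL sphere.
\end{theorem}

\begin{theorem}\cite{Zeeman}\label{zeeman}
A proper PL ball pair of codimension at least three is PL homeomorphic to the standard pair.
\end{theorem}

We also use the following facts from \cite[Chapter 3]{RS}. The closure of the complement of a PL $d$-ball in a PL $d$-sphere is a PL ball (Newman's theorem). Gluing a PL $d$-ball to a PL $d$-manifold along a $(d-1)$-ball in both boundaries does not change the PL type.

By Theorem~\ref{poincare} and Newman's theorem, a compact contractible PL $d$-manifold bounded by a PL sphere is a PL ball if $d\ne4$. For $d=3$ the condition on the boundary holds automatically.

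Let $P$ be a pure $d$-dimensional polyhedral complex with pointed cells. Call a cell $\sigma$ \emph{flat} if $\Delta(P_{>\sigma})$ is a PL sphere, necessarily of dimension $d-\dim\sigma-1$. Let $P^\infty$ be the poset of unbounded cells. If $h$ is a linear functional which is nonconstant on every edge, let $P^+$ and $P^-$ be the posets of cells on which $h$ is unbounded above and below, respectively. Then
\[
\Delta(P^\infty)=\Delta(P^+)\cup\Delta(P^-).
\]

\begin{lemma}\label{core}
\begin{enumerate}
\item[(a)] If all cells are flat, then $\Delta(P)$ is a compact PL $d$-manifold with boundary $\Delta(P^\infty)$.
\item[(b)] If all cells of positive dimension are flat, then $\Delta(P^+)$ and $\Delta(P^-)$ are compact PL $(d-1)$-manifolds with common boundary $\Delta(P^+\cap P^-)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The link of a chain with smallest element $\sigma$ is a join of PL spheres with $\Delta(P_{<\sigma})$. The poset $P_{<\sigma}$ is dual to the poset of nonzero cones in the normal fan of $\overline\sigma$, taken in the span of its directions. The support of this fan is the whole space if $\sigma$ is bounded, and it is a proper full-dimensional convex cone otherwise. So $\Delta(P_{<\sigma})$ is a PL sphere or a PL ball accordingly. This proves (a).

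For $t\gg0$, the level set $\{h=\pm t\}$ of $P$ has face poset $P^\pm$, and its unbounded cells correspond to $P^+\cap P^-$. So (b) follows from (a).
\end{proof}

The next lemma replaces Theorem~\ref{poincare} in dimension four. It uses the observation, familiar from PL Morse theory in low dimensions \cite{GKR}, that a contractible descending link is then a ball.

\begin{lemma}\label{four}
Suppose that $d=4$, that all cells of $P$ are flat, and that $P$ is contractible. Let $h$ be a linear functional which is nonconstant on edges and injective on vertices. Assume that the part of the tangent cone where $h<0$ is contractible at every vertex. Then $\Delta(P)$ is a PL $4$-ball.
\end{lemma}

\begin{proof}
By Lemma~\ref{core}, $F=\Delta(P^-)$ is a compact PL $3$-manifold in the boundary of $\Delta(P)$. Attach a collar $N_0=F\times[0,1]$ to $\Delta(P)$ along $F\times\{1\}$. List the vertices $v_1,\dots,v_m$ in order of increasing $h$, and put $N_i=N_{i-1}\cup\Delta(P_{\ge v_i})$. Then $N_m$ is $\Delta(P)$ together with the collar, so it is PL homeomorphic to $\Delta(P)$.

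The cone $\Delta(P_{\ge v_i})$ is a PL $4$-ball. It meets $N_{i-1}$ in the order complex $D_i$ of
\[
\{\sigma>v_i:\ \inf\nolimits_\sigma h<h(v_i)\}.
\]
By Lemma~\ref{core}(b), applied to the tangent cone at $v_i$, the complex $D_i$ is a compact PL $3$-manifold. It is contractible by hypothesis, so it is a PL $3$-ball. It lies in the boundary of $\Delta(P_{\ge v_i})$. By invariance of domain in $N_m$, it also lies in the boundary of $N_{i-1}$.

It follows by induction that every $N_i$ is PL homeomorphic to $N_0=F\times[0,1]$. Since $N_m$ is contractible, so is $F$. Hence $F$ is a PL $3$-ball, and $\Delta(P)$ is a PL $4$-ball.
\end{proof}

\begin{proposition}\label{ball}
Let $r\ge3$, and let $P$ be a complex with pointed cells whose support $L$ is a monotone cycle. Then $\Delta(P)$ is a PL $r$-ball with boundary $\Delta(P^\infty)$.
\end{proposition}

\begin{proof}
We use induction on $r$. Let $\sigma$ be a cell of positive dimension and let $x\in\sigma$. Applying Lemma~\ref{slice} to $L_x$ a total of $\dim\sigma$ times, we see that $\Delta(P_{>\sigma})$ is the link of a fan which is a monotone cycle of smaller rank. So $\sigma$ is flat, by induction or by Lemma~\ref{real}.

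We first show that $\Delta(P^\infty)$ is a PL sphere. Contracting a flat of rank $r-2$ in $M$ gives a realizable oriented matroid of rank two. Its row space, extended by zeros, is a plane whose nonzero vectors lie in $\Omega$. So the independent pairs $(a,b)$ for which all nonzero vectors of $\R a+\R b$ lie in $\Omega$ form a nonempty open set. Choose such a pair with $a$ generic, and put $h=\ip a\cdot$.

The manifolds $\Delta(P^\pm)$ of Lemma~\ref{core}(b) are contractible by Corollary~\ref{contractible}. Their common boundary is then a homology $(r-2)$-sphere, and in particular it is connected. So their union $\Delta(P^\infty)$ is a closed, simply connected PL manifold with the homology of $S^{r-1}$. If $r\ne5$, it is a PL sphere by Theorem~\ref{poincare}.

If $r=5$, fix $t\gg0$ and consider the level set $L'=L\cap\{h=t\}$, whose face poset is $P^+$. Perturb $b$ so that it is injective on the vertices of $L'$ and nonconstant on its edges. A vertex $v$ of $L'$ lies on an edge of $P$, say with direction $u$, and $L_v=\R u\oplus L'_v$. The vector
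\[
c=b-\frac{\ip bu}{\ip au}\,a
\]
lies in $\Omega$, vanishes on $u$, and agrees with $b$ on $L'_v$. Hence $L'_v(-b)\simeq L_v(-c)$, which is contractible by Theorem~\ref{regular}. By Lemma~\ref{four}, $\Delta(P^+)$ is a PL $4$-ball. The same holds for $\Delta(P^-)$, so their union is a PL $4$-sphere.

Applying what we have just proved to the tangent cones at the vertices of $P$, we see that all cells of $P$ are flat. By Lemma~\ref{core}(a) and Corollary~\ref{contractible}, $\Delta(P)$ is a compact contractible PL manifold bounded by a PL sphere. If $r\ne4$, it is therefore a PL ball. If $r=4$, apply Lemma~\ref{four} to a generic functional in $\Omega$; its hypothesis holds by Theorem~\ref{regular}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Only part 1 remains, and by Lemma~\ref{real} we may assume that $r\ge3$ and $n-r\ge3$. Choose a hyperplane arrangement which contains the hyperplanes $x_e=0$ and $x_e=\pm x_f$, and which has a subcomplex $P$ with support $L$. Let $K=[-t,t]^n$ contain all vertices of the arrangement in its interior.

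The norm $\|x\|_\infty$ is linear on each cell. So the cells of $L\cap K$ are the truncations of the cells of $P$, together with one cell in $\partial K$ for each element of $P^\infty$. Its barycentric subdivision is $\Delta(P)$ with a collar $\Delta(P^\infty)\times[0,1]$ attached. By Proposition~\ref{ball}, $(K,L\cap K)$ is a proper PL ball pair, and by Theorem~\ref{zeeman} it is standard. The pair $(\R^n,L)$ is obtained from it by attaching an open collar, so it is PL homeomorphic to $(\R^n,\R^r)$. The statement about fans follows from the PL invariance of links.
\end{proof}

\section{Connection with Tropical Linear Spaces}\label{sec:trop}

Let $M$ be acyclic of rank $r\geq1$. A \emph{positive flat} is the zero set of a nonnegative covector. The positive flats form the Las Vergnas face lattice, which is graded by rank and in which every interval of length two has four elements \cite[Section 4.1]{RedBook}. The \emph{positive Bergman fan} is
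\[
\widetilde\B^+(M)=\bigl\{w\in\R^E:\ \max_{e\in C^+}w_e=\max_{e\in C^-}w_e\text{ for all circuits }C\bigr\},
\]
and $\B^+(M)\subseteq S^{n-2}$ is its link modulo the line spanned by $(1,\dots,1)$. We recover \cite[Theorem 3.4, Corollaries 3.5 and 5.3]{AKW} in the following form.

\begin{corollary}
A vector $w$ lies in $\widetilde\B^+(M)$ if and only if all the sets $\{e:w_e\le t\}$ are positive flats. The complex $\B^+(M)$ is an unknotted PL $(r-2)$-sphere in $S^{n-2}$.
\end{corollary}

\begin{proof}
If $C\le w-w'$, then $w>w'$ on $C^+$ and $w<w'$ on $C^-$. So $w$ and $w'$ cannot both satisfy the equation of $C$, and $\widetilde\B^+(M)$ is monotone.

Let $L$ be the set of vectors whose sublevel sets are all positive flats. It is a cycle, by the properties of the face lattice just recalled. By orthogonality, a positive flat contains $C^+$ if and only if it contains $C^-$. Hence $L\subseteq\widetilde\B^+(M)$, and equality holds by part 2 of Theorem~\ref{main}. For the second claim, apply part 1 to the slice $w_n=0$, using Lemma~\ref{slice}.
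\end{proof}

Now let $M$ be the underlying oriented matroid of an oriented valuated matroid. We write signed tropical numbers multiplicatively. The valuation then assigns to each circuit $C$ a vector $c\in\R^E$ with sign vector $C$, defined up to positive scaling. The \emph{real tropical linear space} is the fan
\[
\cT=\bigl\{x\in\R^E:\ \max_{e\in\underline C}c_ex_e+\min_{e\in\underline C}c_ex_e=0\text{ for all circuits }C\bigr\},
\]
where $\underline C$ is the support of $C$. The \emph{positive tropical linear space} is the polyhedral set $\cT^+=\{w:(\exp w_e)_{e\in E}\in\cT\}$.

\begin{corollary}
Each of $\cT$ and $\cT^+$, if nonempty, is a maximal monotone set for $M$. Each is carried onto an $r$-dimensional linear subspace by a PL homeomorphism of $\R^n$.
\end{corollary}

\begin{proof}
If $C\le x-y$, then $c_ex_e>c_ey_e$ for all $e\in\underline C$, so $x$ and $y$ cannot both lie in $\cT$. Thus $\cT$ is monotone, and so is $\cT^+$ because $\exp$ is increasing. Near each of its points, $\cT^+$ is a translate of the positive Bergman fan of an oriented matroid of rank $r$ \cite[Proposition 3.21]{ORS}, so it is a cycle. The fan $\cT$ is a cycle because it is homeomorphic to $\R^r$ \cite[Theorem 4.8]{ORS}. Now apply Theorem~\ref{main}.
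\end{proof}

The intrinsic topology of these two spaces is due to \cite{ORS}. The corollary adds their maximality and the type of their embeddings.

\section{The Positive Bergman Complex of a Subdivision}\label{sec:subdiv}

A set $G\subseteq E$ is \emph{acyclic} if the restriction $M|G$ is acyclic, and its \emph{faces} are then the positive flats of $M|G$. Intersections of faces are faces, and so are faces of faces. The faces of $G$ containing a face $H$ correspond to the faces of $(M|G)/H$; see \cite[Sections 4.1, 9.1]{RedBook}. Orthogonality shows that for every circuit $C$:
\begin{equation}\label{face}
\text{if $F$ is a face of $G$, $\underline C\subseteq G$ and $C^+\subseteq F$, then $\underline C\subseteq F$.}
\end{equation}
In a one-element extension $M\cup p$, we write $p\in\conv F$ if some circuit has $C^-=\{p\}$ and $C^+\subseteq F$.

Following \cite{BM}, \cite[Section 9.6]{RedBook} and \cite{Santos}, a \emph{subdivision} of $M$ is a nonempty family of acyclic sets of rank $r$, its \emph{maximal cells}, with the following properties.
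\begin{enumerate}
\item[(S1)] Any two maximal cells intersect in a common face.
\item[(S2)] If $F,G$ are maximal cells and $p\in\conv F\cap\conv G$ in some extension $M\cup p$, then $p\in\conv(F\cap G)$.
\item[(S3)] A face of rank $r-1$ of a maximal cell either is a face of another maximal cell, or lies in a positive flat of $M$ of rank $r-1$.
\end{enumerate}
It is a \emph{triangulation} if its maximal cells are bases. We denote the subdivision by its poset $\cS$ of \emph{cells}, which are the faces of the maximal cells, including $\emptyset$. Property (S1) extends to all cells.

We define the \emph{positive Bergman fan} of $\cS$ to be
\[
\widetilde\B^+(\cS)=\bigl\{x\in\R^E_{\ge0}:\ \{e:x_e\ge s\}\in\cS\text{ for all }s>0\bigr\}.
\]
Its cones are spanned by the indicator vectors $\e_F$ of chains of nonempty cells. Its link $\B^+(\cS)$, the \emph{positive Bergman complex} of $\cS$, is therefore the order complex of $\cS\setminus\{\emptyset\}$.

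\begin{example}
If $M$ is acyclic and $E$ is the only maximal cell, then $\widetilde\B^+(\cS)$ is the nonnegative part of $-\widetilde\B^+(M)$, and $\B^+(\cS)$ is a cone over $\B^+(M)$. If $\cS$ is a triangulation, then $\B^+(\cS)$ is its barycentric subdivision.
\end{example}

Two cells $F,G$ \emph{overlap} on a circuit $C$ if $C^+\subseteq F$, $C^-\subseteq G$ and $\underline C\not\subseteq F\cap G$. In that case $G,F$ overlap on $-C$. By \eqref{face}, two faces of one cell never overlap.

\begin{theorem}\label{subdiv}
Let $\cS$ be a subdivision of an oriented matroid $M$ of rank $r\ge1$.
\begin{enumerate}
\item[1.] No two cells of $\cS$ overlap.
\item[2.] $\B^+(\cS)$ is a PL $(r-1)$-sphere if $M$ is totally cyclic, and a PL $(r-1)$-ball otherwise.
\end{enumerate}
\end{theorem}

We start from a weak form of part 1. For triangulations, it is among the characterizations given by Santos \cite{Santos}.

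\begin{lemma}\label{weak}
Every subdivision has the following property.
\begin{enumerate}
\item[(W)] If cells $F,G$ overlap on $C$, then $|C^+\setminus G|\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{face}, maximal cells containing $F$ and $G$ still overlap on $C$. So we may assume that $F$ and $G$ are maximal. If $C^+\subseteq G$, then \eqref{face} for the face $F\cap G$ of $G$ contradicts the overlap.

Suppose that $C^+=\{b_1,\dots,b_k\}$ and $C^+\setminus G=\{b_k\}$. Since $F$ is acyclic, $C^-\ne\emptyset$. Let $p$ be the lexicographic extension $[b_1^+,\dots,b_k^+]$ \cite[Section 7.2]{RedBook}. The restriction of $M\cup p$ to $\underline C\cup p$ is realized by vectors with $\sum_{C^+}v_e=\sum_{C^-}v_e$ and
\[
v_p=\sum_{i=1}^k\eps^iv_{b_i}=\sum_{i<k}(\eps^i-\eps^k)v_{b_i}+\eps^k\sum_{e\in C^-}v_e
\]
for small $\eps>0$. Hence $p\in\conv F\cap\conv G$, and (S2) gives $p\in\conv(F\cap G)$.

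Choose a covector $Y$ of $M\cup p$ which is nonnegative on $F$, with zero set $F\cap G$ there. Orthogonality gives $Y_p=0$. Orthogonality with the circuit $(C^+,\{p\})$ then shows that $Y$ vanishes on $C^+$. So $b_k\in G$, a contradiction.
\end{proof}

For the induction it is convenient to change the axioms. A \emph{closed complex} is the poset of faces of a nonempty family of acyclic sets of rank $r$, such that (S1) and (W) hold and every cell of rank $r-1$ lies in at least two maximal cells.

The \emph{link} of a cell $H$ consists of the sets $G\setminus H$, for cells $G\supseteq H$, viewed in $M/H$. Every circuit of $M/H$ has the form $C\setminus H$ for a circuit $C$ of $M$. So (W) passes to links, and links in closed complexes are closed complexes.

\begin{proposition}\label{closed}
In a closed complex $\cS$ no two cells overlap, and $L=\widetilde\B^+(\cS)$ is a monotone cycle.
\end{proposition}

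\begin{proof}
The facets of $L$ correspond to chains $F_1\subset\dots\subset F_r$ of cells of ranks $1,\dots,r$. An omitted term $F_i$ can be restored in exactly two ways if $i<r$, and in at least two ways if $i=r$. So $L$ is a cycle.

Next we observe that a failure of monotonicity produces an overlap. Suppose that $C\le x-y$ with $x,y\in L$. Let $s$ be the minimum of $\max(x_e,y_e)$ over $e\in\underline C$. After replacing $(x,y,C)$ by $(y,x,-C)$ if necessary, it is attained at some $e\in C^-$. Then $s=y_e>x_e\ge0$, and
\begin{equation}\label{overlap}
F=\{f:x_f\ge s\}\ \text{ and }\ G=\{f:y_f\ge s\}\ \text{ overlap on }C,
\end{equation}
because $e\notin F$.

We now use induction on $r$. If $r\le2$, then every circuit has $|C^+|\le1$ or $|C^-|\le1$. So (W) excludes all overlaps, and $L$ is monotone by \eqref{overlap}.

Let $r\ge3$. If $F,G$ overlap on $C$ and $H=F\cap G$, then $C\setminus H$ is a nonzero vector of $M/H$. The disjoint cells $F\setminus H$ and $G\setminus H$ of the link overlap on any circuit below this vector. By induction we must have $H=\emptyset$. Thus \emph{only disjoint cells can overlap}.

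We claim that $L$ is monotone near each nonzero point $x_0\in L$. Let the cell $H$ be the support of $x_0$, and let $2\delta$ be its smallest positive coordinate. Suppose that $C\le x-y$, where $x,y\in L$ are at $\ell^\infty$-distance less than $\delta$ from $x_0$. Take $F,G$ as in \eqref{overlap}. If $s>\delta$, then both are faces of $H$. If $s\le\delta$, then both contain $H$. In neither case can they overlap, which proves the claim.

Let $L'$ be the closure of a component of $L\setminus\{0\}$. By Corollary~\ref{local} it is a monotone cycle, and so it is maximal. Suppose that $\e_F\notin L'$ for some cell $F$. Then $F$ is nonempty, and it is disjoint from the support of every point of $L'$. Choose $f\in F$. Since $\e_{\{f\}}\notin L'$, there are $y\in L'$ and a circuit $C\le\e_{\{f\}}-y$. Then $C^+\subseteq\{f\}$, and $C^-$ lies in the support $G$ of $y$. So $F,G$ overlap on $C$, contrary to (W).

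Therefore $L=L'$ is monotone. Finally, if disjoint cells $F,G$ overlapped on $C$, we would have $C\le\e_F-\e_G$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{subdiv}]
A cell of rank $r-1$ lies in at most two maximal cells. Otherwise its link, which has rank one, would have three disjoint nonempty cells. Two of these would overlap on a circuit $(\{e\},\{f\})$, contrary to (W). Let $\partial\cS$ consist of the cells of rank $r-1$ that lie in exactly one maximal cell, together with their faces.

Suppose that $\partial\cS$ is empty; by (S3) this holds when $M$ is totally cyclic. Then $\cS$ is a closed complex. By Proposition~\ref{closed} and Theorem~\ref{main}, it has no overlaps and $\B^+(\cS)$ is a PL sphere. Moreover, $M$ must be totally cyclic in this case. Indeed, a nonzero nonnegative covector $Y$ would give an element $-Y\in\Omega$ that is nowhere positive on $\widetilde\B^+(\cS)$, contrary to Corollary~\ref{contractible}.

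Now suppose that $\partial\cS$ is nonempty. Let $M\cup q$ be the lexicographic extension $[1^-,\dots,n^-]$. By (S3), each $F\in\partial\cS$ lies in the zero set of a nonnegative cocircuit of $M$, and this extends to a cocircuit of $M\cup q$ which is negative at $q$. By orthogonality,
\begin{equation}\label{cone}
\text{no circuit of $M\cup q$ satisfies $q\in C^+\subseteq F\cup q$.}
\end{equation}
In particular, $q$ is a coloop of the restriction to $F\cup q$. So this set is acyclic, and its faces are the sets $H$ and $H\cup q$, where $H$ is a face of $F$. Put
\[
\cS'=\cS\cup\{F\cup q:F\in\partial\cS\}.
\]

We claim that $\cS'$ is a closed complex in $M\cup q$. Property (S1) follows from the description of the faces. By \eqref{cone}, no overlap occurs on a circuit containing $q$, so (W) is inherited from $\cS$. Each cell of $\cS$ of rank $r-1$ now lies in two maximal cells. The remaining cells of rank $r-1$ have the form $H\cup q$, where $H\in\partial\cS$ has rank $r-2$. The number of chains $H\subset F\subset G$ in $\cS$ is even, because intervals of length two have four elements. So $H$ lies in an even, positive number of cells of $\partial\cS$ of rank $r-1$. This proves the claim.

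By Proposition~\ref{closed} and Theorem~\ref{main}, there are no overlaps and $\B^+(\cS')$ is a PL $(r-1)$-sphere. The link of its vertex $\{q\}$ is isomorphic to $\Sigma=\Delta(\partial\cS\setminus\{\emptyset\})$, so $\Sigma$ is a PL sphere. The nonempty sets $F$ and $F\cup q$ with $F\in\partial\cS$ form the poset $\partial\cS\times\{0<1\}$ with its minimum removed. Its order complex is PL homeomorphic to the cone over $\Sigma$ \cite{Walker}, so it is a PL $(r-1)$-ball in $\B^+(\cS')$. The closure of its complement is $\B^+(\cS)$, which is therefore a PL ball by Newman's theorem.
\end{proof}

For triangulations, Theorem~\ref{subdiv} removes the Euclidean hypothesis from Anderson's theorem \cite{Anderson}. It also shows that the circuit admissibility assumed by Rambau \cite{Rambau} always holds.

\begin{corollary}
Every triangulation of an oriented matroid $M$ of rank $r\ge1$ is a PL $(r-1)$-sphere if $M$ is totally cyclic, and a PL $(r-1)$-ball otherwise. No circuit of $M$ has both its positive part and its negative part among the simplices of the triangulation.
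\end{corollary}

One cannot go on to conclude that triangulations are shellable, since Rudin's triangulation of a tetrahedron is not \cite{Rudin}.

\raggedright

\end{document}
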